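\documentclass[12pt,a4paper]{amsart}
\usepackage[margin=28mm]{geometry}
\usepackage{amssymb,enumerate,hyperref}

\newtheorem{te}{Theorem}[section]
\newtheorem{p}[te]{Proposition}
\newtheorem{lemma}[te]{Lemma}
\newtheorem{cor}[te]{Corollary}
\newtheorem{qu}[te]{Question}
\theoremstyle{definition}
\newtheorem{de}[te]{Definition}

\newcommand{\zz}{\mathbb Z}
\newcommand{\qq}{\mathbb Q}
\newcommand{\rr}{\mathbb R}
\newcommand{\ff}{\mathbb F}
\newcommand{\ve}{\varepsilon}
\newcommand{\nn}{\mathfrak n}
\newcommand{\fa}{\mathfrak a}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\SR}{SR}
\DeclareMathOperator{\df}{def}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Stat}{Stat}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Fix}{Fix}

\begin{document}
\title{Polynomial stability in permutations and polynomial growth}
\author{Claude}
\date{Autonomous unpublished manuscript}

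\begin{abstract}
The stability rate of a finitely presented group measures how far permutations satisfying its relations up to an error $\delta$ can be from an exact solution. We prove that a finitely presented virtually solvable group has a polynomial stability rate if and only if it is virtually nilpotent. In every other case the rate is at least of order $1/\log(1/\delta)$, and this is the exact order for the Baumslag--Solitar groups $BS(1,n)$, $n\geqslant2$. The positive direction rests on polynomial versions of the finite approximation of action traces and of the Newman--Sohler theorem.
\end{abstract}
\maketitle

\section{Introduction}

Two permutations $p,q$ of a finite set $X$ are compared through their \emph{normalised Hamming distance}
$$d_H(p,q)=\frac{|\{x\in X: px\neq qx\}|}{|X|}.$$
Consider the equation $tat^{-1}=a^2$ and the system $[[a,b],a]=[[a,b],b]=1$, with permutations as unknowns. In both cases an almost solution is known to be close to a solution, uniformly in $|X|$. We shall see that the two cases differ sharply when one asks how close. An error $\delta$ in the system can be repaired at a cost which is a power of $\delta$. The same error in the equation may cost $1/\log(1/\delta)$.

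In general, let $G=\langle S\mid E\rangle$ be a finite presentation. An \emph{almost action} is a non-empty finite set $X$ together with a permutation $s_X$ for each $s\in S$. Its \emph{defect} and its \emph{distance to the actions} are
$$\df(X)=\max_{w\in E}d_H(w_X,1),\qquad \dist(X)=\min_{\beta\colon G\to \mathrm{Sym}(X)}\ \max_{s\in S}d_H(s_X,\beta(s)),$$
where $\beta$ runs over homomorphisms. The \emph{stability rate} is
$$\SR_G(\delta)=\sup\{\dist(X):\df(X)\leqslant\delta\}.$$
The group is \emph{stable in permutations} if $\SR_G(\delta)\to0$ as $\delta\to0$, and \emph{polynomially stable} if $\SR_G(\delta)\leqslant C\delta^{1/C}$ for some $C$. Neither property depends on the presentation \cite{AP15,BM21}.

Finite groups are stable by \cite{GR09}, and finitely generated abelian groups by \cite{AP15}. Becker, Lubotzky and Thom \cite{BLT19} characterised the stable amenable groups, and deduced that virtually polycyclic groups and the groups $BS(1,n)$ are stable. Arzhantseva and P\u aunescu \cite{AP23} recast this criterion in terms of action traces and extended it to equations with coefficients. The results on amenable groups are obtained by passing to a limit, and give no rate.

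The quantitative theory was started by Becker and Mosheiff \cite{BM21}, who proved that finitely generated abelian groups are polynomially stable. More recently, Bradford \cite{Bra26} constructed finitely generated stable groups whose quantitative behaviour is arbitrarily poor, and Dogon and Vidick \cite{DV26} proved polynomial stability of the lamplighter group in the Hilbert--Schmidt metric. To our knowledge, it was not known whether the Heisenberg group, $BS(1,2)$, or any polycyclic group of exponential growth is polynomially stable in permutations. Our main result decides this for all solvable groups.

\begin{te}\label{te:main}
A finitely presented virtually solvable group is polynomially stable if and only if it is virtually nilpotent.
\end{te}

By the Milnor--Wolf theorem, polynomial stability and polynomial growth are thus the same condition in this class. Theorem~\ref{te:main} combines the next two statements, which also show that there is a gap.

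\begin{te}[Theorem~\ref{te:nil}]
Every finitely generated virtually nilpotent group is polynomially stable.
\end{te}

\begin{te}[Theorem~\ref{te:lower}]
Let $G$ be finitely presented and virtually solvable, but not virtually nilpotent. There is $c>0$ such that $\SR_G(\delta)\geqslant c/\log(1/\delta)$ for all sufficiently small $\delta>0$.
\end{te}

The logarithm cannot be improved.

\begin{te}[Theorem~\ref{te:BS}]
For $n\geqslant2$, the stability rate of $BS(1,n)$ is of exact order $1/\log(1/\delta)$.
\end{te}

The proof of polynomial stability has the same two steps as the qualitative criterion of \cite{BLT19,AP23}. One finds a finite action with the right local statistics, and then conjugates it close to the given almost action. The difficulty is that $X$ may have only about $1/\delta$ points. Hence every radius, every index, and the number of kinds of pieces into which $X$ is cut must be polynomially bounded. For the lower bound we delete a point from a finite action, as Becker and Lubotzky \cite{BL20} did for Kazhdan groups. Property (T) is replaced by two facts: suitable affine actions have logarithmic diameter, and primitive solvable groups have no non-trivial elements of small support.

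Section~\ref{sec:prel} contains notation and effective facts on nilpotent groups. Section~\ref{sec:traces} constructs the finite actions, and Section~\ref{sec:conj} proves the conjugacy theorem and polynomial stability. The lower bound is in Section~\ref{sec:lower} and the Baumslag--Solitar groups are in Section~\ref{sec:BS}. Section~\ref{sec:open} records two further results and some questions.

\section{Preliminaries}\label{sec:prel}

We write $|g|$ for word length and $B_R$ for the ball of radius $R$ in $G$. An almost action $X$ is regarded as a graph with labelled edges $x\to sx$, and $B(x,r)$ is a ball in the underlying undirected graph. Distances between probability measures are taken in total variation. The following facts are immediate.
\begin{itemize}
\item If $\df(X)\leqslant\delta$ and $X$ is not an action, then $|X|\geqslant1/\delta$.
\item A product of $A$ conjugates of relators and their inverses moves at most $A\df(X)|X|$ points.
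\item Changing each generator by at most $\ve$ in $d_H$ changes a word of length $\ell$ by at most $\ell\ve$.
\end{itemize}

\begin{de}[Regular points / local statistics]
A point $x\in X$ is \emph{$R$-regular} if any two words of length at most $R$ which are equal in $G$ send $x$ to the same point. For such $x$, put
$$\sigma_R(x)=\{g\in B_R:gx=x\}.$$
For other points, $\sigma_R(x)$ is a special symbol $*$. We denote by $\Stat_R(X)$ the law of $\sigma_R(x)$ for uniform $x\in X$.
\end{de}

For an action, $\Stat_R(X)$ consists of Benjamini--Schramm statistics. By inclusion-exclusion, it carries the same information as the action trace $A\mapsto|\Fix(A)|/|X|$ of \cite{AP23} on subsets of $B_R$. If $x$ is $R$-regular and $R\geqslant2r+1$, then $\sigma_R(x)$ determines the rooted labelled ball $B(x,r)$.

\subsection{Coordinates}
From here to the end of Section~\ref{sec:conj}, $G$ is finitely generated and virtually nilpotent. For $x\geqslant2$, the symbol $\poly(x)$ denotes a quantity at most $Cx^C$, with $C$ depending only on the presentation and on the choices fixed in this subsection. We use that $|B_R|$ is within constant factors of a power of $R$ \cite{Bas72}, and that $G$ has a polynomial Dehn function \cite{GHR03}.

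Choose a torsion-free nilpotent normal subgroup $N_0$ of finite index, of class at most $c$. Let $\nn$ be its rational Mal'cev Lie algebra and $h=\dim\nn$. The group $G$ acts on $\nn$ by $\Ad$. Let $Q$ be a common denominator for the coefficients of the iterated brackets of length at most $c$ in the Baker--Campbell--Hausdorff (BCH) formula.

The additive span of $\log N_0$ is a $G$-invariant lattice, some multiple of which lies in $\log N_0$ \cite[Chapter~6]{Seg83}. A sufficiently divisible multiple $\Lambda$ therefore satisfies
$$\Lambda\subseteq\log N_0,\qquad[\Lambda,\Lambda]\subseteq Q\Lambda.$$
Then $N=\exp\Lambda$ is a normal subgroup of $G$ of finite index $e$. Fix a transversal $\mathcal T$ of $N$ in $G$.

Fix a basis $y_1,\dots,y_h$ of $\Lambda$ whose tails $\Lambda_i=\zz y_i+\dots+\zz y_h$ satisfy $[\Lambda,\Lambda_i]\subseteq\Lambda_{i+1}$. Put $u_i=\exp y_i$ and $N_i=\exp\Lambda_i$. The $u_i$ generate $N$, and the $i$-th coordinate is a homomorphism $N_i\to\zz$ with kernel $N_{i+1}$. Let $\|\cdot\|$ be the maximum norm in this basis. By the BCH formula, $\|\log g\|\leqslant\poly(R)$ for $g\in N\cap B_R$.

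Suppose that a subgroup $\fa\leqslant\Lambda$ satisfies $[\Lambda,\fa]\subseteq Q\fa$. In the BCH expansions of $\exp(y)\exp(a)$, $\exp(a)\exp(y)$ and $\exp(-y)\exp(y+a)$, with $y\in\Lambda$ and $a\in\fa$, every non-linear term lies in $\fa$. Hence $\exp\fa$ is normal in $N$, and
\begin{equation}\label{eq:cosets}
\exp y\equiv\exp y'\pmod{\exp\fa}\quad\Longleftrightarrow\quad y-y'\in\fa.
\end{equation}
For an ideal $V$ of $\nn$, write $\Lambda_V=\Lambda\cap V$. Since $[\Lambda,\Lambda_V]\subseteq Q\Lambda\cap V=Q\Lambda_V$, formula \eqref{eq:cosets} applies to $k\Lambda_V$, to $q\Lambda$, and to their sums.

\subsection{Local stabilisers}
Bounds of the following kind are known from the algorithmic theory of nilpotent groups \cite{MMNV22}. We include a proof.

\begin{lemma}\label{lem:gen}
Let $A\subseteq B_R$, $R\geqslant2$, and $L=\langle A\rangle$. Every element of $L\cap B_R$ is a product of $\poly(R)$ elements of $A^{\pm1}$. Moreover, $L$ is generated by at most $h+e$ elements of length $\poly(R)$.
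\end{lemma}
\begin{proof}
The cosets of $L\cap N$ in $L$ have representatives which are products of fewer than $e$ elements of $A^{\pm1}$. The Schreier generators of $L\cap N$ are then products of fewer than $2e$ such elements. So it suffices to treat $A\subseteq N_i$, with $h-i+1$ generators in the conclusion. We use descending induction on $i$.

Let $\pi\colon N_i\to\zz$ be the $i$-th coordinate and $\pi(L)=d\zz$. If $d=0$, the induction hypothesis applies. Otherwise let $\rho=\poly(R)$ bound $|\pi|$ on $N_i\cap B_R$. A sum of terms $\pm\pi(a)$, $a\in A$, with value $d$ can be reordered so that its partial sums stay in $[-\rho,\rho]$. After removing repetitions of partial sums, we obtain a product $u$ of at most $2\rho+1$ elements of $A^{\pm1}$ with $\pi(u)=d$.

For $a\in A$, put $b_0=au^{-\pi(a)/d}$ and $b_{l+1}=b_l^{-1}ub_lu^{-1}$, so that $b_c=1$. The subgroup generated by all the $b_l$, for all $a\in A$, is normalised by $u^{\pm1}$, and together with $u$ it generates $L$. Thus it equals $L\cap N_{i+1}$. Each $b_l$ is a product of $\poly(R)$ elements of $A^{\pm1}$. Finally, each $g\in L\cap B_R$ is $g'u^j$ with $|j|\leqslant\rho$ and $g'\in L\cap N_{i+1}$ of length $\poly(R)$. Apply the induction hypothesis to the $b_l$, at a radius $\poly(R)$.
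\end{proof}

\begin{lemma}\label{lem:reg}
Let $X$ be an almost action and $R\geqslant2$.
\begin{enumerate}[(i)]
\item At most $\poly(R)\df(X)|X|$ points are not $R$-regular.
\item There is $R^+=\poly(R)$, $R^+\geqslant R$, such that $\langle\sigma_R(x)\rangle\cap B_R=\sigma_R(x)$ for every $R^+$-regular point $x$.
\item As $X$ and the $R^+$-regular point $x$ vary, $\sigma_R(x)$ takes only $\poly(R)$ values.
\end{enumerate}
\end{lemma}
\begin{proof}
Choose a geodesic word $w_g$ for each $g\in G$. A point $x$ is $R$-regular if $sw_gx=w_{sg}x$ for all $g\in B_{R-1}$ and $s\in S^{\pm1}$. These are $\poly(R)$ relations, each of area $\poly(R)$, which gives (i). By Lemma~\ref{lem:gen}, an element of $\langle\sigma_R(x)\rangle\cap B_R$ is represented by a word of length $\poly(R)$ fixing $x$. This gives (ii). Assertion (iii) follows from (ii) and the second part of Lemma~\ref{lem:gen}.
\end{proof}

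\section{Effective approximation of action traces}\label{sec:traces}

\subsection{Conjugates of a subgroup}
Averaging the conjugates of a subgroup over a F{\o}lner set is an idea used by Levit and Lubotzky \cite{LL22}. We need a version with polynomial bounds, in which one averaging measure serves for all subgroups.

\begin{p}\label{p:average}
Let $R\geqslant2$ and $0<\eta\leqslant1/2$. There is a probability measure $\mu$ on $G$, supported in a ball of radius $\poly(R/\eta)$, with the following property. For every subgroup $L\leqslant G$ there are a positive integer $q\leqslant\poly(R/\eta)$ and a subgroup $L^*\supseteq\exp(q\Lambda)$ such that the law of $gLg^{-1}\cap B_R$, for $g$ distributed according to $\mu$, is within $\eta$ of $\Stat_R(G/L^*)$.
\end{p}
\begin{proof}
Let $\tau>0$ be a parameter, to be chosen with $1/\tau\leqslant\poly(R/\eta)$. By polynomial growth, there is a ball $U$ in the generators $u_i^{\pm1}$ of $N$, of radius $\poly(1/\tau)$, with $|u_i^{\pm1}U\setminus U|\leqslant\tau|U|$ for all $i$. Let $\mu$ be the law of $tu$, where $t\in\mathcal T$ and $u\in U$ are uniform and independent.

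Conjugation by $t$ changes lengths by a bounded amount. So, after increasing $R$ by a constant, it suffices to find $L^*$ such that the following laws are within $\eta$:
$$uLu^{-1}\cap B_R,\ \ u\in U,\qquad\text{and}\qquad uL^*u^{-1}\cap B_R,\ \ u\in N/\exp(q\Lambda).$$
Put $H=LN$ and $\Omega=H/L$. The group $N$ is transitive on $\Omega$. Let $\nu$ be the law of the point $uL$, $u\in U$. Each $u_i^{\pm1}$ moves $\nu$ by at most $\tau$.

\emph{Step 1: recurrence.} Let $0<\theta\leqslant1$ and $\tau\leqslant\theta^3/200$. If $\nu(A)\geqslant\theta$, then for each $i$ there is $1\leqslant j\leqslant5/\theta$ with
\begin{equation}\label{eq:rec}
\nu(A\cap u_i^jA)\geqslant\theta^2/20.
\end{equation}
Indeed, put $J=\lceil4/\theta\rceil\leqslant5/\theta$. The sets $u_i^jA$, $0\leqslant j<J$, have measure at least $\theta/2$, so their measures add up to at least $2$. Two of them therefore meet in measure at least $2/J^2$. Translating back costs at most $J\tau\leqslant\theta^2/40$.

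From now on $\theta=\eta/(2|B_R|)$. We take $\tau$ small enough to apply \eqref{eq:rec} $c$ times in succession.

\emph{Step 2: kernel pairs.} A \emph{kernel pair} $(V,k)$ consists of an $\Ad(H)$-invariant ideal $V$ of $\nn$ and an integer $k\geqslant1$ such that $M=\exp(k\Lambda_V)$ acts trivially on $\Omega$. It has \emph{size at most $s$} if $k\leqslant s$ and $V$ is spanned by vectors of $\Lambda$ of norm at most $s$. For instance, $(0,1)$ is a kernel pair of size at most $1$. Put
$$I=\exp\Lambda_V,\qquad T=\{g\in H:[g,N]\subseteq I,\ g^e\in I\}.$$
The group $N/I$ is torsion-free. The centraliser of $N/I$ in $H/I$ has a central subgroup of finite index, so its commutator subgroup is finite by Schur's theorem. Its torsion elements therefore form a subgroup, which is $T/I$. Thus $T$ is normal in $H$, and $T\cap N=I$.

\emph{Claim.} Let $(V,k)$ have size at most $s$. If some $g\in(H\cap B_R)\setminus T$ has $\nu(\Fix g)\geqslant\theta$, then there is a kernel pair $(V',k')$ with $V'\supsetneq V$, of size $\poly(sR/\eta)$.

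We first find $w\in N\setminus I$, of length $\poly(R/\eta)$, which is central in $N/I$ and has a fixed point in $\Omega$. If $[g,N]\subseteq I$, take $w=g^e$. Otherwise some $u_i$ does not commute with $g$ modulo $I$. Apply \eqref{eq:rec} to $A=\Fix g$. The element
$$g_1=g^{-1}u_i^jgu_i^{-j}\in N$$
fixes a set of measure at least $\theta^2/20$. It is not in $I$, because roots are unique in the torsion-free nilpotent group $N/I$. If $g_1$ is not central in $N/I$, repeat the construction with $g_1$ in place of $g$. The element obtained at the $l$-th stage lies in the $l$-th term of the lower central series of $N$. Hence we reach $w$ after at most $c$ stages.

Let $z=\log w$. Then $z\notin V$, $[\nn,z]\subseteq V$, and $\|z\|\leqslant\poly(R/\eta)$. For $u\in N$ we have $\Ad(u)z-z\in\Lambda_V$. By \eqref{eq:cosets}, $\exp(kz)$ is central in $N/M$. It has a fixed point and $N$ is transitive, so it acts trivially on $\Omega$. The same then holds for its conjugates in $H$. Put
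$$\fa=k\Lambda_V+\sum_{t\in\mathcal T\cap H}\zz\,k\Ad(t)z,\qquad V'=\qq\fa.$$
The space $V'$ is an $\Ad(H)$-invariant ideal. Since $[\Lambda,\fa]\subseteq Qk\Lambda_V$, the exponential is additive on $\fa$ modulo $M$. Hence $\exp\fa$ acts trivially on $\Omega$. The lattice $\fa$ contains a basis of $V'$ of norm $\poly(sR/\eta)$. By Hadamard's inequality, $k'=[\Lambda_{V'}:\fa]\leqslant\poly(sR/\eta)$. As $k'\Lambda_{V'}\subseteq\fa$, the claim follows.

The claim can be applied at most $h$ times. Starting from $(0,1)$, we arrive at a kernel pair $(V,k)$ of size at most $s=\poly(R/\eta)$ such that
\begin{equation}\label{eq:rare}
\nu(\Fix g)<\theta\qquad\text{for all }g\in(H\cap B_R)\setminus T.
\end{equation}
The bound $s$ depends neither on $L$ nor on $\tau$. We may therefore also require $s^h\tau\leqslant\eta/2$.

\emph{Step 3: equidistribution.} Let $L_0=L\cap T$, so that $M\subseteq L_0$. By \eqref{eq:rare},
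$$uLu^{-1}\cap B_R=uL_0u^{-1}\cap B_R$$
for all but a proportion $\eta/2$ of $u\in U$. For $g\in T$ and $y\in\Lambda$ we have $\Ad(g)y-y\in\Lambda_V$. Multiplying by $k$ shows that $\exp(k\Lambda)$ centralises $T/M$. Thus $uL_0u^{-1}$ depends only on the image of $u$ in $N/\exp(k\Lambda)$. This group has order $k^h$, hence diameter at most $k^h$. So the image of a uniform $u\in U$ is within $k^h\tau\leqslant\eta/2$ of the uniform distribution.

\emph{Step 4: separation.} Let $q$ be a multiple of $k$ and $L^*=L_0\exp(q\Lambda)$. It remains to choose $q\leqslant\poly(R/\eta)$ so that
$$L_1\exp(q\Lambda)\cap B_R=L_1\cap B_R$$
for every $N$-conjugate $L_1$ of $L_0$.

Suppose that $g=g_1w\in B_R$, with $g_1\in L_1$ and $w\in\exp(q\Lambda)$. Since $g_1\in T$, the elements $g^e$ and $[g,u_i]$ lie in $\exp(\Lambda_V+q\Lambda)$. Their logarithms have norm $\poly(R)$. By Cramer's rule, $V$ is the common kernel of integer linear forms with coefficients at most $h!\,s^h$ in absolute value. The values of these forms on our logarithms are divisible by $q$, and are bounded by $\poly(sR)$. We choose $q$ larger than this bound, so that they vanish. Then $g\in T$, and consequently
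$$w\in T\cap\exp(q\Lambda)=\exp(q\Lambda_V)\subseteq M\subseteq L_1.$$
Hence $g\in L_1$, as required.
\end{proof}

\subsection{Finite models of almost actions}

\begin{te}\label{te:model}
Let $R\geqslant2$ and $0<\eta\leqslant1/2$. There is $P=\poly(R/\eta)$ such that, if $\df(X)\leqslant1/P$ and $|X|\geqslant P$, then some action $Y$ of $G$ has $|Y|=|X|$ and $\Stat_R(Y)$ within $\eta$ of $\Stat_R(X)$.
\end{te}
\begin{proof}
Take $\mu$ from Proposition~\ref{p:average}, with $\eta/2$ in place of $\eta$. Let $B_\rho$ contain its support and put $R'=R+2\rho$. Let $X'$ be the set of $(R')^+$-regular points. For $x\in X'$, put $L_x=\langle\sigma_{R'}(x)\rangle$. By Lemma~\ref{lem:reg}(ii),
$$\sigma_R(w_gx)=gL_xg^{-1}\cap B_R\qquad(g\in B_\rho),$$
where $w_g$ is a fixed geodesic word for $g$. Each $w_g$ permutes $X$. So if $x\in X$ is uniform and $g$ is independent with law $\mu$, then $\sigma_R(w_gx)$ has law $\Stat_R(X)$. It follows that $\Stat_R(X)$ is within $\eta/2+|X\setminus X'|/|X|$ of the average of $\Stat_R(G/L_x^*)$ over $x\in X'$.

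Each $L_x^*$ contains some $\exp(q\Lambda)$, of index $eq^h\leqslant\poly(R/\eta)$, and is generated by $h+e$ elements by Lemma~\ref{lem:gen}. Hence only $\poly(R/\eta)$ subgroups occur. If a subgroup $L^*$ occurs for $m$ points of $X'$, take $\lfloor m/[G:L^*]\rfloor$ copies of $G/L^*$. Form the disjoint union and add fixed points until there are $|X|$ points. The number of added points is at most $|X\setminus X'|+\poly(R/\eta)$. By Lemma~\ref{lem:reg}(i), a suitable $P$ makes the errors other than $\eta/2$ add up to at most $\eta/2$.
\end{proof}

\section{Polynomial stability of nilpotent groups}\label{sec:conj}

The Newman--Sohler theorem \cite{NS13} says that hyperfinite graphs with close local statistics are close. To obtain polynomial bounds, we cut both graphs into pieces belonging to a polynomially long list. Random radii around a net are a standard way to partition a doubling space, see \cite{GKL03}.

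\begin{te}\label{te:conj}
There is a constant $C$ with the following property. For $0<\ve\leqslant1/4$ there are $R,P\leqslant\poly(1/\ve)$ such that, if $X$ is an almost action, $Y$ is an action, $|X|=|Y|\geqslant P$, and $\Stat_R(X)$ is within $\ve$ of $\Stat_R(Y)$, then some bijection $\phi\colon X\to Y$ satisfies
$$d_H(s_X,\phi^{-1}s_Y\phi)\leqslant C\ve\qquad(s\in S).$$
\end{te}
\begin{proof}
Put
$$n=|X|,\quad r=\lceil1/\ve\rceil,\quad m=\lceil|B_r|/\ve\rceil,\quad R_1=(m+10)r,\quad R=\max\{2R_1+1,(13r)^+\}.$$
In this proof, regular means $R$-regular. All points of $Y$ are regular, so at most $\ve n$ points of $X$ are not.

We perform the following random construction on $X$ and on $Y$. Independently, give each point $x$ a uniform label in $\{1,\dots,m\}$ and a uniform radius $\rho_x\in\{r,\dots,2r-1\}$. For $j=1,\dots,m$ in turn, declare a point $x$ with label $j$ to be a \emph{centre} if no other point of $B(x,r)$ has label $j$ or is already a centre. Distinct centres are at distance greater than $r$. Whether $x$ is a centre depends only on the labels in $B(x,mr)$.

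Call two points equivalent if they belong to exactly the same balls $B(z,\rho_z)$ around centres. A \emph{cell} is an equivalence class contained in at least one such ball. Its \emph{type} is its isomorphism class as an induced labelled graph. The cell of $x$, if there is one, lies in $B(x,4r)$. It is determined by the centres in $B(x,6r)$ and their radii, hence by the data in $B(x,R_1)$.

\emph{Few edges are cut.} Choose a maximal family of disjoint sets $B_{\lfloor r/4\rfloor}g$ with $g\in B_{6r}$. By the growth estimate, it has at most $K$ members for a constant $K$. The corresponding sets $B_{\lfloor r/2\rfloor}g$ cover $B_{6r}$. Consequently, for regular $x$, the ball $B(x,6r)$ is covered by $K$ sets of diameter at most $r$, and contains at most $K$ centres.

A point whose label is not repeated in its $r$-ball is within distance $r$ of a centre. So a regular point lies in no cell with probability at most $|B_r|/m\leqslant\ve$. Given the centres, each ball $B(z,\rho_z)$ separates $x$ from $sx$ with probability at most $1/r$. Call $x$ \emph{exceptional} if it lies in no cell, or if some $sx$, $s\in S$, lies outside its cell. The expected number of exceptional points of $X$ is at most $(2+K|S|)\ve n$.

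\emph{There are few types.} For regular $x$, the type of its cell is determined by $\sigma_{13r}(x)$ and by at most $K$ pairs in $B_{6r}\times\{r,\dots,2r-1\}$, which record the nearby centres and their radii. By Lemma~\ref{lem:reg}(iii), all these types belong to a fixed list $\mathcal K$ of cardinality $\poly(1/\ve)$.

\emph{The types have nearly equal frequencies.} For $\kappa\in\mathcal K$, let $Z_\kappa(X)$ count the regular points of $X$ in cells of type $\kappa$, and define $Z_\kappa(Y)$ likewise. The law of the type of the cell of a regular point $x$ depends only on $\sigma_R(x)$. Therefore
$$\sum_\kappa|\mathbb EZ_\kappa(X)-\mathbb EZ_\kappa(Y)|\leqslant2\ve n.$$
Points at distance greater than $2R_1$ contribute independently, so each count has variance at most $n|B_{2R_1}|$. Thus
$$\mathbb E\sum_\kappa|Z_\kappa(X)-Z_\kappa(Y)|\leqslant2\ve n+2|\mathcal K|\sqrt{n|B_{2R_1}|}\leqslant3\ve n$$
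as soon as $n\geqslant P$, for a suitable $P=\poly(1/\ve)$.

Fix an outcome in which this sum and the number of exceptional points are both $O(\ve n)$. Counting also the non-regular points in cells changes the sum by at most $\ve n$. We can therefore match cells of $X$ with isomorphic cells of $Y$ so that only $O(\ve n)$ points are left over. Extend these isomorphisms to a bijection $\phi$. Then $\phi(sx)=s\phi(x)$ whenever $x$ is a non-exceptional point of a matched cell.
\end{proof}

\begin{te}\label{te:nil}
Every finitely generated virtually nilpotent group is polynomially stable.
\end{te}
\begin{proof}
Let $0<\ve\leqslant1/4$. Take $R$ from Theorem~\ref{te:conj}, and apply Theorem~\ref{te:model} with this $R$ and $\eta=\ve$. Let $P=\poly(1/\ve)$ exceed the thresholds in both theorems. If $\df(X)\leqslant1/P$, then either $X$ is an action or $|X|\geqslant P$. In the second case Theorem~\ref{te:model} provides an action $Y$, and Theorem~\ref{te:conj} gives $\dist(X)\leqslant C\ve$. Hence $\SR_G(1/P)\leqslant C\ve$, which is a polynomial rate.
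\end{proof}

\section{Solvable groups of exponential growth}\label{sec:lower}

\begin{te}\label{te:lower}
Let $G$ be finitely presented and virtually solvable, but not virtually nilpotent. There is $c>0$ such that $\SR_G(\delta)\geqslant c/\log(1/\delta)$ for all sufficiently small $\delta>0$.
\end{te}

We use the following consequence of the work of Groves \cite{Gro78} and Breuillard \cite{Bre07}.

\begin{te}\label{te:groves}
A finitely generated solvable group which is not virtually nilpotent has a finite index subgroup admitting a homomorphism to the affine group $K\rtimes K^\times$ of a field $K$, with image not virtually nilpotent.
\end{te}

\subsection{Affine actions with short translations}
We start with a statement about digit expansions. The use of integer recurrence sequences in it goes back to Konyagin \cite{Kon92}.

\begin{lemma}\label{lem:digits}
Let $f\in\zz[x]$ be non-constant, with distinct complex roots, none of which is zero or a root of unity. There is $C$ such that, for every prime $p$ not dividing the leading coefficient, each element of $\zz[x]/(p,f)$ is represented by a polynomial of degree at most $C\log p$ with coefficients in $[-C,C]$.
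\end{lemma}
\begin{proof}
Let $f=\sum_{j=0}^df_jx^j$, with roots $\lambda_1,\dots,\lambda_d$, and let $m\geqslant d$. Suppose that a non-zero integer sequence $r_0,\dots,r_m$ satisfies
$$\sum_jf_jr_{i+j}=0\quad(0\leqslant i\leqslant m-d),\qquad\max_i|r_i|<p.$$
Write $r_i=\sum_j\alpha_j\lambda_j^i$ and choose $j$ with $\alpha_j\neq0$. For $0\leqslant i\leqslant m-d+1$, the number $\alpha_j\lambda_j^i$ is a linear combination of $r_i,\dots,r_{i+d-1}$ with fixed algebraic coefficients. Its logarithmic Weil height is thus at most $\log p+O(1)$. Comparing the two extreme values of $i$ gives
$$(m-d+1)\operatorname{ht}(\lambda_j)\leqslant2\log p+O(1).$$
By Kronecker's theorem, $\operatorname{ht}(\lambda_j)>0$. So we may fix $m=O(\log p)$ for which no such sequence exists.

Identify real polynomials of degree at most $m$ with $\rr^{m+1}$, with the maximum norm. Let $W$ be the real span of the $x^if$, $0\leqslant i\leqslant m-d$. The image of $p\zz^{m+1}$ is a lattice in the $d$-dimensional normed space $\rr^{m+1}/W$. The dual space is $W^\perp$ with the $\ell^1$-norm, and the dual lattice consists of the vectors $r/p$, where $r$ is an integer solution of the recurrence. Every non-zero dual vector therefore has norm at least $1$.

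By the transference theorem \cite[Chapter~XI]{Cas59}, the covering radius of a lattice, multiplied by the least norm of a non-zero dual vector, is bounded by a constant $C_d$ depending only on the dimension. Hence each $y\in\zz^{m+1}$ can be written as
$$y=py'+\sum_i\beta_ix^if+y'',\qquad y'\in\zz^{m+1},\quad\beta_i\in\rr,\quad\|y''\|\leqslant C_d.$$
Rounding the $\beta_i$ to integers gives a representative of $y$ modulo $(p,f)$ of norm at most $C_d+\sum_j|f_j|$. Finally, every class has a representative $y$ of degree less than $d$.
\end{proof}

\begin{p}\label{p:affine}
Let $G$ be as in Theorem~\ref{te:lower}. There are a solvable normal subgroup $G_0$ of finite index $e$, a finite symmetric generating set $S_0$ of $G_0$, and a constant $C$, with the following property. For all large $M$ there are an integer $q\in[M,M^C]$ and an action $\alpha$ of $G$ on a set $X$ such that:
\begin{enumerate}[(i)]
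\item $X$ is the union of $e$ orbits $X_1,\dots,X_e$ of $G_0$, each of size $q$;
\item $V=\alpha([G_0,G_0])$ is abelian and is transitive on each $X_i$;
\item each composition factor of the $G_0$-module $V$ has order $q$;
\item each element of $V$ is represented by a word in $S_0$ of length at most $C\log q$.
\end{enumerate}
\end{p}
\begin{proof}
By Theorem~\ref{te:groves}, there is a solvable normal subgroup $G_0$ of finite index acting on a field $K$ by maps $x\mapsto\chi(g)x+\xi(g)$, with image not virtually nilpotent. Then some $\lambda\in\chi(G_0)$ has infinite order, and some element of $[G_0,G_0]$ acts as a translation by $b\neq0$. Only these two properties will be used.

We may assume that $K$ is a global field. Indeed, let $A$ be the finitely generated domain generated by $b^{-1}$ and all the $\chi(g),\xi(g)$. We need a homomorphism from $A$ to a global field under which $\lambda$ keeps infinite order. If $\lambda$ is algebraic over $\qq$, use the Nullstellensatz over $\qq$. In characteristic $p$, use it over $\ff_p(\lambda)$. If $\lambda$ is transcendental over $\qq$, all but finitely many integer specialisations of $\lambda$ extend to homomorphisms $A\to\overline\qq$ \cite[Proposition~5.23]{AM69}.

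Let $t_1,\dots,t_e$ be a transversal of $G_0$ and $\chi_i(g)=\chi(t_i^{-1}gt_i)$. Each $\chi_i$ has infinite image. A rational vector space is not a finite union of proper subspaces, so there is $z\in G_0$ with all $\chi_i(z)$ of infinite order. Choose $S_0$ containing $z$. Put $D=[K:\qq]$ in characteristic zero, and $D=\max_i[K:\ff_p(\chi_i(z))]$ in characteristic $p$.

At all but finitely many places of $K$, the ring $A$ consists of integral elements. Take such a place, with finite residue field $k'$ of characteristic $p$, and denote reduction by a bar. Let $k\subseteq k'$ be the subfield generated by $\bar\chi(G_0)$, and put $q=|k|$. We have
\begin{equation}\label{eq:degree}
[k':\ff_p(\bar\chi_i(z))]\leqslant D\qquad(1\leqslant i\leqslant e).
\end{equation}
We can arrange $M\leqslant q\leqslant M^C$. In characteristic zero, take a place above a prime in $[M,2M]$. In characteristic $p$, take one above an irreducible polynomial in $\chi_1(z)$ of degree $\lceil\log_pM\rceil$.

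Choose a $k$-linear map $\pi\colon k'\to k$ with $\pi(\bar b)\neq0$. Then $G_0$ acts on $k$ by $x\mapsto\bar\chi(g)x+\pi(\bar\xi(g))$. Let $X$ be the induced $G$-set. It is the union of $e$ copies $X_i$ of $k$, on which $G_0$ acts affinely with multipliers $\bar\chi_i$. The group $V$ acts on them by translations, so it is a submodule of $\bigoplus_{i=1}^ek$. Each summand is irreducible, because $\bar\chi_i(G_0)=\bar\chi(G_0)$ generates $k$. The projection of $V$ to each summand is non-zero, hence surjective. This proves (i)--(iii).

By \eqref{eq:degree}, $V$ has length at most $eD$ as a $\zz[z]$-module. Let $V_j$ be the $\zz[z]$-span of the images of $g[s,s']g^{-1}$, where $s,s'\in S_0$ and $g$ has $S_0$-length at most $j$. As $G_0$ acts on $V$ through an abelian group, this chain increases strictly until it reaches $V$. Thus $V=V_{eD}$. So $V$ is a sum of boundedly many modules $\zz[z]v$, where $v$ is represented by a word $w$ of bounded length.

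Each element of $\zz[z]v$ has the form $\sum_{j=0}^mc_jz^jv$, with $m=O(\log q)$ and bounded integers $c_j$. In positive characteristic this follows from $\dim_{\ff_p}V\leqslant e\log_pq$. In characteristic zero it follows from Lemma~\ref{lem:digits}, applied to the product $f$ of the distinct primitive minimal polynomials of the $\chi_i(z)$, since $p$ and $f(z)$ annihilate $V$. Such an element is represented by the word
$$w^{c_0}zw^{c_1}z\cdots zw^{c_m}z^{-m},$$
of length $O(\log q)$. This proves (iv).
\end{proof}

\subsection{Rigidity of the affine actions}
We recall some elementary facts on a finite primitive permutation group. A non-trivial abelian normal subgroup is regular and minimal normal. If the group is solvable, it has such a subgroup. The fixed points of a non-identity element, if any, then form a coset of a proper subgroup of it. So a non-identity element moves at least half of the points.

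\begin{p}\label{p:rigid}
There is $c>0$ with the following property. Let $\alpha,X,q$ be as in Proposition~\ref{p:affine}, with $q\geqslant3$. Every action $\beta$ of $G$ on $X$ with a global fixed point satisfies
$$\max_{s\in S}d_H(\alpha(s),\beta(s))\geqslant c/\log q.$$
\end{p}
\begin{proof}
For each $v\in V$, choose a word $w_v$ in $S_0$ of length at most $\Delta=C\log q$ representing it. Suppose that the inequality fails. If $c$ is small enough, then for every word $w$ in $S_0$ of length at most $3\Delta+2$,
\begin{equation}\label{eq:close}
|\{x\in X:\alpha(w)x\neq\beta(w)x\}|\leqslant q/(4e).
\end{equation}

Fix $i$. By averaging, there is $x\in X_i$ with $\alpha(w_v)x=\beta(w_v)x$ for all but a proportion $1/(4e)$ of $v\in V$. Let $B\subseteq X_i$ be the set of these common images. Since $V$ is transitive on $X_i$,
$$|B|\geqslant\Bigl(1-\frac1{4e}\Bigr)q\geqslant\frac{3q}4.$$
The orbit $O_i=\beta(G_0)x$ contains $B$. We claim that $q$ divides $|O_i|$.

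Choose an equivariant map $\psi\colon O_i\to Z$ onto a primitive $G_0$-set with $|Z|\geqslant2$. Its fibres have equal size. If $w$ has length at most $3\Delta+2$ and $\alpha(w)=1$, then by \eqref{eq:close} the permutation $\beta(w)$ moves fewer than half of the points of $O_i$. As $G_0$ is solvable, $w$ acts trivially on $Z$. Apply this to the words
$$w_vw_{v'}w_{v+v'}^{-1},\qquad sw_vs^{-1}w_{s\cdot v}^{-1}\qquad(v,v'\in V,\ s\in S_0).$$
It follows that the action of the $w_v$ on $Z$ defines a $G_0$-equivariant homomorphism from $V$ onto an abelian normal subgroup $\overline V$ of the primitive group on $Z$.

Suppose that $\overline V$ is trivial. Then $\psi$ is constant on $B$, with value $\psi(x)$. For $s\in S_0$ we have $|B\cap\alpha(s)B|\geqslant q/2$, so $B\cap\beta(s)B\neq\emptyset$ by \eqref{eq:close}. Thus $G_0$ fixes $\psi(x)$, which contradicts $|Z|\geqslant2$.

Hence $\overline V$ is regular on $Z$ and is an irreducible quotient of $V$. By Proposition~\ref{p:affine}(iii), $|Z|=q$, and the claim follows.

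Any two of the orbits $O_i$ are equal or disjoint. So their union has cardinality divisible by $q$, and at least $eq-q/4$. It is therefore all of $X$. Each $O_i$ has at least $q$ points, so $\beta$ has no global fixed point. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{te:lower}]
Take $X$ from Proposition~\ref{p:affine} and remove a point $x_0$. Let each $s\in S$ act on $X'=X\setminus\{x_0\}$ by the first return map of $\alpha(s)$. A relator $w$ fixes every point whose $\alpha$-trajectory along $w$ avoids $x_0$, and at most $|w|$ points of $X'$ fail to have this property. Thus $\df(X')\leqslant C_1/q$ for a constant $C_1$.

Any action of $G$ on $X'$ extends to $X$ by fixing $x_0$. By Proposition~\ref{p:rigid},
$$\dist(X')\geqslant\frac c{\log q}-\frac2q.$$
Given a small $\delta$, take $M=C_1/\delta$. Then $\df(X')\leqslant\delta$ and $\log q=O(\log(1/\delta))$, which gives the assertion.
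\end{proof}

Theorems~\ref{te:nil} and~\ref{te:lower} together prove Theorem~\ref{te:main}.

\section{Examples with logarithmic rate}\label{sec:BS}

We use the presentation $BS(1,n)=\langle a,u\mid au=ua^n\rangle$. The marker rule in the next proof is adapted from the winnowing algorithm of \cite{SWA03}.

\begin{te}\label{te:BS}
Let $n\geqslant2$. There are $c,C>0$ such that, for all sufficiently small $\delta>0$,
$$\frac c{\log(1/\delta)}\leqslant\SR_{BS(1,n)}(\delta)\leqslant\frac C{\log(1/\delta)}.$$
\end{te}
\begin{proof}
The lower bound is Theorem~\ref{te:lower}. For the upper bound, let $\df(X)\leqslant\delta$. Call an $a$-cycle \emph{short} if its length is at most $\delta^{-1/2}$, and \emph{sound} if $aux=ua^nx$ at each of its points.

\emph{Short cycles.} The short cycles which are not sound contain at most $\delta^{1/2}|X|$ points. The permutation $u$ maps a sound cycle of length $\ell$ onto a union of $a$-cycles of length $\ell/\gcd(\ell,n)$.

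Let $X_{\mathrm{sh}}$ be the union of the short cycles, and $X_0$ the union of those whose length is coprime to $n$. For $k=\lceil\log_2\delta^{-1/2}\rceil$, the permutation $u^k$ sends all but $k\delta^{1/2}|X|$ points of $X_{\mathrm{sh}}$ into $X_0$. Hence $|X_{\mathrm{sh}}\setminus X_0|\leqslant k\delta^{1/2}|X|$. We make these points fixed.

On $X_0$, the map $u$ sends the sound cycles of each length injectively to cycles of that length. Extend this to a permutation of the cycles of that length. On each remaining cycle, redefine $u$ so that $au=ua^n$. This is possible because $a^n$ is again a single cycle there. We obtain an action on $X_0$.

\emph{Long cycles.} After changing $u$ at no more than $\delta^{1/2}|X|$ points, we may assume that it permutes $X_1=X\setminus X_{\mathrm{sh}}$. The relation then fails at no more than $3\delta^{1/2}|X|$ points of $X_1$.

Put $m=\lfloor\gamma\log(1/\delta)\rfloor$, where $\gamma>0$ is a small constant with $n^m\leqslant\delta^{-1/4}$. Call a quantity \emph{negligible} if it is at most $n^{O(m)}\delta^{1/8}|X|$, with implied constant independent of $\gamma$. For $0\leqslant j\leqslant2m$, the identity
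\begin{equation}\label{eq:BS}
au^jx=u^ja^{n^j}x
\end{equation}
fails at no more than $n^{O(m)}\delta^{1/2}|X|$ points of $X_1$. Cut the $a$-cycles of $X_1$ into \emph{blocks} of between $\ell$ and $2\ell$ consecutive points, where $\ell=\lceil\delta^{-1/8}\rceil$.

For $1\leqslant j\leqslant m$ and $|i|\leqslant2\ell$, consider $F=\{x\in X_1:u^jx=a^ix\}$. Put $K=\lfloor\delta^{-1/4}\rfloor$. Let $F'$ consist of those $x\in F$ for which \eqref{eq:BS} holds at $a^{kn^j}x$ for all $0\leqslant k<K$. If $x\in F'$ and $a^{kn^j}x\in F$ with $0<k<K$, then $a^{k(n^j-1)}x=x$. This is impossible on a long cycle. Hence $F'$ has $K$ disjoint translates, and $|F|\leqslant n^{O(m)}\delta^{1/4}|X|$. Summing over $i$ and $j$, we see that the points
$$u^{-m}x,\ u^{-m-1}x,\ \dots,\ u^{-2m}x$$
lie in distinct blocks for all but a negligible number of $x$.

Give the blocks independent uniform labels in $[0,1]$, and let $\lambda(x)$ be the label of the block of $x$. Define
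$$B=\Bigl\{x\in X_1:\min_{m\leqslant j\leqslant2m}\lambda(u^{-j}x)\text{ is attained at }j=m\text{ or at }j=2m\Bigr\}.$$
We can fix the labels so that $|B|$ is at most $2|X|/(m+1)$ plus a negligible quantity. Among any $m$ consecutive points of a $u$-orbit, one lies in $B$. Indeed, their windows cover $2m$ consecutive labels, and the least of these is at an end of one of the windows. So the first return time $r(x)$ of $x\in B$ to $B$ under $u$ is at most $m$. The towers $\{u^jx:0\leqslant j<r(x)\}$, $x\in B$, partition $X_1$.

Membership of $x$ in $B$, and the value $r(x)$, depend only on $\lambda(u^{-j}x)$ for $0\leqslant j\leqslant2m$. By \eqref{eq:BS}, outside a negligible set we have
$$\lambda(u^{-j}ax)=\lambda(a^{n^j}u^{-j}x)=\lambda(u^{-j}x)\qquad(0\leqslant j\leqslant2m).$$
Thus $B$ splits into a negligible number of $a$-intervals on which $r$ is constant. Shorten each by fewer than $n$ points, so that its length is congruent to $1$ modulo $n$. The towers over the discarded points have negligible total size, and we make their points fixed.

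Let $\{a^ix:0\leqslant i<L\}$ be one of the resulting intervals, with return time $r$. Identify the point $u^ja^ix$ with $(j,i)\in\{0,\dots,r-1\}\times\zz/L\zz$, and define
$$a'(j,i)=(j,i+n^j),\qquad u'(j,i)=\begin{cases}(j+1,i),&j<r-1,\\(0,n^{-r}i),&j=r-1.\end{cases}$$
These permutations satisfy $a'u'=u'(a')^n$. The map $u'$ differs from $u$ only on the top level. The map $a'$ differs from $a$ only where $i+n^j\geqslant L$ or where \eqref{eq:BS} fails at $a^ix$. Altogether,
$$\dist(X)\leqslant\frac2{m+1}+n^{O(m)}\delta^{1/8}.$$
For sufficiently small $\gamma$, the last term is at most $\delta^{1/16}$. This proves the upper bound.
\end{proof}

\section{Further results and questions}\label{sec:open}

\subsection{Beyond solvable groups}
By the Tits alternative, a finitely generated amenable linear group is virtually solvable. Theorem~\ref{te:main} therefore gives the following.

\begin{cor}
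A finitely presented amenable linear group is polynomially stable if and only if it has polynomial growth.
\end{cor}

In Section~\ref{sec:lower}, solvability was used only to find an affine quotient and to control finite primitive actions. So the same proof yields a more general statement.

\begin{te}
Let $G$ be finitely presented. Suppose that some finite index subgroup has only solvable finite quotients, and has a solvable quotient which is not virtually nilpotent. Then $\SR_G(\delta)\geqslant c/\log(1/\delta)$ for some $c>0$ and all sufficiently small $\delta>0$.
\end{te}

\subsection{Open questions}
For polycyclic groups of exponential growth, we have proved only a lower bound on the rate.

\begin{qu}
Does every virtually polycyclic group satisfy $\SR_G(\delta)\leqslant C(\log(1/\delta))^{-1/C}$ for some $C$ and all small $\delta$?
\end{qu}

The exponent produced by the proof of Theorem~\ref{te:nil} is presumably far from optimal.

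\begin{qu}
What is the exact stability rate of the Heisenberg group? For a nilpotent group, is the optimal exponent determined by the degree of growth?
\end{qu}

It is asked in \cite{AP23} whether a finitely presented amenable group which is not elementary amenable can be stable. Our results do not answer this. A positive answer to the next question would show that such a group cannot have a polynomial rate.

\begin{qu}
Is every finitely presented, amenable, polynomially stable group virtually nilpotent?
\end{qu}

\end{document}
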